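\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cube}{\mathcal{C}}
\newcommand{\grid}{\mathcal{G}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
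\newcommand{\Op}{\mathcal{O}_{\preceq}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mc}[2]{\langle #1\rangle^{\mathrm{mc}}_{#2}}
\newcommand{\can}[2]{\langle #1\rangle^{\mathrm{can}}_{#2}}

\begin{document}

\begin{center}
{\large\bf Eigenstate Thermalization Hypothesis for Spin Systems\\ with Few-Body Interactions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.9\textwidth}\footnotesize
{\bf Abstract.} We prove the strong Eigenstate Thermalization Hypothesis for $N$ free spins-$\frac12$ perturbed by a weak random interaction that couples a large but fixed number $k$ of spins at a time. Every eigenvector with non-extremal energy density agrees on all local observables with the Gibbs state of the same energy, and all off-diagonal overlaps are small. The error relative to the microcanonical ensemble can be made an arbitrarily high power of $1/N$ by increasing $k$ and weakening the coupling. Consequently, every initial state in this energy range thermalizes. The Hamiltonian has dimension $2^N$ but only polynomially many random parameters. In place of a local law, the proof uses a factorization of the Hamiltonian on polynomials in its own couplings.
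\end{minipage}
\end{center}

\section{Introduction}

The \emph{Eigenstate Thermalization Hypothesis} (ETH) of Deutsch \cite{Deutsch} and Srednicki \cite{Srednicki} is the standard explanation of why isolated quantum systems obey statistical mechanics. In its strong form, it says that \emph{all} eigenvectors $\uu_j$ of an interacting many-body Hamiltonian, with eigenvalues $e_j$ away from the spectral edges, satisfy
\begin{equation}\label{eq:intro}
\langle \uu_j,B\uu_l\rangle\approx\delta_{jl}\mc{B}{e_j}
\end{equation}
for few-body observables $B$, where $\mc{B}{E}$ is the microcanonical average. Deutsch argued that an extremely weak generic interaction between otherwise free particles should already produce \eqref{eq:intro}. To make the problem tractable, he replaced the interaction by a random matrix with independent entries.

After such a replacement, ETH is well understood. It is known with the optimal rate for Wigner matrices \cite{CES}, for Wigner-type matrices \cite{ER}, for random band matrices \cite{ERband}, for correlated mean-field ensembles throughout the spectrum \cite{EHR}, and for an arbitrary Hamiltonian perturbed by a small Wigner matrix \cite{CEH}. Our starting point is the work of Erd\H{o}s and Riabov \cite{ER}, which allows many matrix entries to vanish and identifies the thermal state through the vector Dyson equation. In all these ensembles, however, the number of random parameters is at least the dimension of the Hilbert space. Read as Hamiltonians of $N$ spins, they contain terms acting on a positive fraction of all spins. A physical interaction involves boundedly many particles at a time, so it has $N^{O(1)}$ parameters in dimension $2^N$.

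Much less is known for few-body Hamiltonians. The \emph{weak} ETH, which concerns most eigenvectors, holds for translation-invariant systems, but it also holds for integrable ones and does not imply thermalization from all initial states; see the review \cite{MIKU}. The strong ETH is supported by numerics \cite{RDO,SHU}, and it fails in specially constructed models \cite{SM}. Thermalization from random initial states can be proved without it \cite{HH}. For the Sachdev--Ye--Kitaev model, a mesoscopic local law and delocalization bounds were obtained recently as a first step towards ETH \cite{BC}. To our knowledge, \eqref{eq:intro} for all local observables and all bulk eigenvectors has not been established for any spin-$\frac12$ Hamiltonian with few-body interactions.

Our main result, Theorem \ref{th:ETH}, proves it in the setting that Deutsch had in mind. We consider
\[
H=\sum_{i}h_iZ_i+\frac{\lambda}{N^{k/2}}\sum_{i_1,\dots,i_k}\bigl(g'_{i_1\dots i_k}Z_{i_1}\cdots Z_{i_k}+g_{i_1\dots i_k}X_{i_1}\cdots X_{i_k}\bigr),
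\]
with random fields $h_i$, Gaussian couplings, a large fixed $k$, and $\lambda$ a negative power of $N$. At $\lambda=0$, every eigenvector has $\langle \uu_j,Z_i\uu_j\rangle=\pm1$. We show that the perturbation, although its norm tends to zero, changes this to $-\tanh(\beta h_i)+O(1/N)$ for every spin and every bulk eigenvector. Here $\beta$ is the inverse temperature corresponding to $e_j$.

We now describe the ideas of the proof. In the eigenbasis of the $Z_i$, we have $H=D+\lambda V$, where $D$ is diagonal and $V$ is a hopping term on the hypercube. The matrix of variances of $V$ defines a vector Dyson equation as in \cite{AEK,ER}, with a solution $m$ concentrated on an energy shell of width about $\lambda^2$. The difficulty is that each coupling appears in $2^N$ entries of $V$. In fact, all terms of $V$ commute, so $V$ alone is not described by a Dyson equation at all. For the same reason, the covariance parameter in the theory of intrinsic freeness \cite{BBvH} is exponentially large.

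The first idea is that freeness is restored on the energy shell. Let $H$ act on vector-valued polynomials in the couplings, and split $\lambda V=b+b^*$ into annihilation and creation parts. This representation is classical; it has recently been used to derive norm bounds for Gaussian matrices in \cite{BKNPW}. The term that distinguishes $b$ from a free annihilation operator requires the same transition to be resonant from two different configurations. The diagonal part of the interaction detunes these two transitions, and a Schur test then shows that this term is small in operator norm (Lemma \ref{lem:cross}). The detuning is the \emph{spectral diffusion} of \cite{GMPB}, which was proposed there as a mechanism for delocalization in Fock space \cite{AGKL}.

The second idea replaces the two-resolvent local laws of \cite{CES,ER} by the factorization
\[
H-E\approx(1+bm)(m^{-1}+b^*).
\]
It turns an approximate eigenvector of $H$ into two approximate eigenvectors of operators whose adjoints are nearly isometric. These are analogous to the non-backtracking eigenvectors of Anantharaman and Sabri \cite{AS}. Their mass distributions are almost stationary for the Markov chain given by Fermi's golden rule. Thus ETH is reduced to the mixing of a classical chain. Since we treat every eigenvector, all estimates on this chain must hold from each of the exponentially many configurations, and most of Section \ref{sec:aux} is devoted to this uniformity.

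\subsection{Notations}
Let $[N]:=\{1,\dots,N\}$, and let $\cube:=\{-1,1\}^N$, with the Hamming distance. On $\ell^2(\cube)$, the Pauli matrix $Z_i$ multiplies by $x_i$, and $X_i$ flips the $i$-th coordinate. Functions on $\cube$ are identified with diagonal matrices, so $\norm{f}=\max_x|f(x)|$. A \emph{Pauli string} $B$ is a tensor product of Pauli matrices and identities, and its \emph{weight} $|B|$ is the number of non-identity factors. Diagonal Pauli strings are called \emph{$Z$-strings}.

For $A\subset[N]$, the configuration $x^A$ is obtained from $x$ by flipping the spins in $A$. For $\alpha\in[N]^r$, the configuration $x^\alpha$ is obtained by flipping $\alpha_1,\dots,\alpha_r$ one after another, and $X_\alpha:=X_{\alpha_1}\cdots X_{\alpha_r}$, $Z_\alpha:=Z_{\alpha_1}\cdots Z_{\alpha_r}$. We write $\Av_\alpha$ for the uniform average over $\alpha$. The kernel of the simple random walk on $\cube$ is denoted by $\K$, so that $\K^r[f](x)=\Av_{\alpha\in[N]^r}f(x^\alpha)$.

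\section{Main Results}

\begin{Def}[Weakly Interacting Spins]\label{def:model}
Let $k$ be odd.\footnote{For even $k$, the parity $\prod_iZ_i$ would be an additional conserved quantity.} Let $h_i$, $i\in[N]$, be uniform on $[1,2]$, and let $g_\alpha,g'_\alpha$, $\alpha\in[N]^k$, be standard real Gaussians, all independent. For $\lambda>0$, set
\begin{equation}\label{eq:H}
H:=H_0+\lambda(W+V),\quad H_0:=\sum_ih_iZ_i,\quad W:=\sum_{\alpha}\frac{g'_\alpha Z_\alpha}{N^{k/2}},\quad V:=\sum_\alpha \frac{g_\alpha X_\alpha}{N^{k/2}}.
\end{equation}
\end{Def}

The extreme eigenvalues of $H$ are $\pm(\frac32+o(1))N$. For $\kappa\in(0,1)$, we define the \emph{bulk} by
\[
\mathcal I_\kappa:=\{E\in\R:|E|\le(\tfrac32-\kappa)N\}.
\]
As $\kappa\to0$, it exhausts all non-zero temperatures. The microcanonical and canonical averages are
\[
\mc{B}{E}:=\frac{\Tr[B\,\one(|H_0-E|\le\lambda)]}{\Tr[\one(|H_0-E|\le\lambda)]},\qquad
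\can{B}{E}:=\frac{\Tr[B\,\ee^{-\beta_EH_0}]}{\Tr[\ee^{-\beta_EH_0}]},
\]
where $\beta_E$ solves $-\sum_ih_i\tanh(\beta_Eh_i)=E$.

\begin{theorem}[Eigenstate Thermalization Hypothesis for Few-Body Interactions]\label{th:ETH}
There is an absolute constant $C_0$ with the following property. Fix an odd $k\ge2000\,C_0$ and $\kappa\in(0,1)$. Let $N\ge N_0(k,\kappa)$ and
\begin{equation}\label{eq:lambda}
N^{-k/2000}\le\lambda\le N^{-C_0}.
\end{equation}
Let $e_j$ and $\uu_j$ be the eigenvalues and orthonormal eigenvectors of $H$. Then, with probability at least $1-\exp(-N^{1/4})$, the estimates
\begin{align}
\bigl|\langle\uu_j,B\uu_l\rangle-\delta_{jl}\mc{B}{e_j}\bigr|&\le\lambda^{1/100},\label{eq:ETH}\\
\bigl|\langle\uu_j,B\uu_j\rangle-\can{B}{e_j}\bigr|&\le C(k,\kappa)\,|B|/N\label{eq:Gibbs}
\end{align}
hold simultaneously for all $e_j,e_l\in\mathcal I_\kappa$ and all Pauli strings $B$ with $|B|\le\sqrt N$.
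\end{theorem}

No eigenvector in the bulk is excluded, so the dynamical consequence needs no typicality assumption on the initial state.

\begin{cor}[Thermalization]\label{cor:dyn}
Under the same assumptions and with the same probability, the following holds for all $B$ as above and all unit vectors $\psi$ in the spectral subspace of $\mathcal I_\kappa$. Let
\[
B_\psi(t):=\langle \ee^{-\ii tH}\psi,B\ee^{-\ii tH}\psi\rangle,\qquad B_\psi^{\mathrm{th}}:=\sum_j|\langle\uu_j,\psi\rangle|^2\mc{B}{e_j}.
\]
Then, for every $\tau\ge\lambda^{-3}$,
\begin{equation}\label{eq:dyn}
\Bigl|\frac1{\tau}\int_0^{\tau}B_\psi(t)\,\dd t-B^{\mathrm{th}}_\psi\Bigr|\le\lambda^{1/100},\qquad
\lim_{\tau'\to\infty}\frac1{\tau'}\int_0^{\tau'}\bigl|B_\psi(t)-B^{\mathrm{th}}_\psi\bigr|^2\dd t\le\lambda^{1/50}.
\end{equation}
\end{cor}

\begin{remark}[Subsystems]
Expanding in Pauli strings, we see from \eqref{eq:Gibbs} that the reduced density matrix of $\uu_j$ on any set of $\ell\le\sqrt N$ spins differs from that of the Gibbs state by $O(\ell2^\ell/N)$ in trace norm.
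\end{remark}

\begin{remark}[Scope]
The interaction is all-to-all and weak, and $k$ is large; we do not optimize the numerical constants. We do not treat two-body or short-range interactions. The rate in \eqref{eq:ETH} is polynomial in $N$, whereas an exponential rate is expected.
\end{remark}

\subsection{Narrow Spectral Windows}

From now on, \eqref{eq:lambda} is assumed, $N$ is large, and all Pauli strings have weight at most $\sqrt N$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $k$ and $\kappa$. An event holds \emph{with high probability} if it fails with probability $O(\exp(-N^{1/3}))$. Our small parameter is $\lambda$, and we can afford to lose fixed powers of $N$.

\begin{Def}[Polynomial domination]\label{def:prec}
We write $X\preceq Y$ if $X\le N^CY$ for all $N\ge N_0(k,\kappa)$, where $C$ is an absolute constant. In particular, $C$ does not depend on $k$, $\kappa$, $\lambda$ or $C_0$. We write $X=\Op(Y)$ if $\norm{X}\preceq Y$.
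\end{Def}

For example, $\log(1/\lambda)\preceq1$. Only finitely many exponents $C$ occur in the proof. We choose $C_0$ last, so large that all products $N^C\lambda^{c}$ with absolute $c>0$ that arise below tend to zero. Set
\begin{equation}\label{eq:param}
\Gamma:=\lambda^2,\qquad\delta:=\lambda^{1/6},\qquad\grid:=\delta\Gamma\,\mathbb Z\cap\mathcal I_{\kappa/2}.
\end{equation}
We call a triple $(E_1,E_2,\varepsilon)$ with $E_1,E_2\in\grid$ \emph{admissible} if
\[
E_1=E_2\ \text{ and }\ \varepsilon=\delta^{1/5},\qquad\text{or}\qquad|E_1-E_2|\ge\tfrac14\delta^{1/5}\Gamma\ \text{ and }\ \varepsilon=\delta.
\]
In the first case we put $\mathring B:=B-\mc{B}{E_1}$, and in the second case $\mathring B:=B$. Our main technical result controls all superpositions of eigenvectors from a narrow window.

\begin{theorem}[Window Estimate]\label{th:window}
Let $\Pi(E,\varepsilon)$ be the spectral projection of $H$ onto the interval $[E-\varepsilon\Gamma,E+\varepsilon\Gamma]$. With high probability, for all admissible triples and all Pauli strings $B$,
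\begin{equation}\label{eq:window}
\bigl\lVert\Pi(E_1,\varepsilon)\,\mathring B\,\Pi(E_2,\varepsilon)\bigr\rVert\preceq\delta^{1/10}=\lambda^{1/60}.
\end{equation}
\end{theorem}

We also need the following fact, which is proved in Appendix \ref{app:ens}.

\begin{lemma}[Equivalence of Ensembles]\label{lem:ens}
With high probability, for all $E\in\grid$, all $|E'-E|\le\Gamma$ and all Pauli strings $B$, the average $\mc{B}{E'}$ is well defined, and
\[
\bigl|\mc{B}{E'}-\mc{B}{E}\bigr|\preceq\lambda,\qquad\bigl|\mc{B}{E'}-\can{B}{E'}\bigr|\lesssim|B|/N.
\]
\end{lemma}

\subsection{Proof of Eigenstate Thermalization}

\begin{proof}[Proof of Theorem \ref{th:ETH}]
Let $\eta:=\delta^{1/5}\Gamma$. If $|e_j-e_l|\le\eta/2$, apply \eqref{eq:window} with $E_1=E_2$ equal to the point of $\grid$ closest to $e_j$. Otherwise, apply it with the points of $\grid$ closest to $e_j$ and to $e_l$. Together with Lemma \ref{lem:ens}, this shows that the left-hand side of \eqref{eq:ETH} is $\Op(\lambda^{1/60})$. Both \eqref{eq:ETH} and \eqref{eq:Gibbs} follow for large $C_0$.
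\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
Cut $\mathcal I_\kappa$ into consecutive intervals of length $\eta/4$, with spectral projections $\Pi_a$. For $|a-a'|\le1$, the block $\Pi_aB\Pi_{a'}$ is given by \eqref{eq:window} up to $\Op(\lambda^{1/60})$. Hence, by Lemma \ref{lem:ens}, these blocks contribute $B_\psi^{\mathrm{th}}+\Op(\lambda^{1/60})$ to $B_\psi(t)$ at every time. For $|a-a'|\ge2$, the time average $Y$ of $\ee^{\ii tH}\Pi_aB\Pi_{a'}\ee^{-\ii tH}$ over $[0,\tau]$ satisfies
\[
(|a-a'|-1)\tfrac\eta4\norm{Y}\le\norm{HY-YH}\le2/\tau .
\]
These blocks therefore contribute $\Op(1/(\tau\eta))=\Op(\lambda^{29/30})$ in total. This proves the first bound.

For the second bound we use the argument of \cite{SF}. We claim that almost surely the spectrum is simple and each non-zero difference $e_j-e_l$ occurs at most twice. This fails only on an algebraic set of parameters, because it says that $\prod_{j\ne l}(z-e_j+e_l)$ has no root at zero and no triple root. So one example suffices. Take $V=0$ and generic $h,g'$. The diagonal entries $H(x)$ are then distinct. Suppose that $H(x)-H(y)=H(x')-H(y')$ with $x\ne y$. The terms $Z_i$ force $x-y=x'-y'$, so $x'=x$ on the set $A$ where $x$ and $y$ differ. The terms $Z_iZ_{i'}Z_{i''}$ with $i\in A$ and $i',i''\notin A$ force $x'=\pm x$ outside $A$. This proves the claim. Consequently, the infinite-time mean of $B_\psi(t)$ is $\sum_j|\langle\uu_j,\psi\rangle|^2\langle\uu_j,B\uu_j\rangle$, and its variance is at most $2\max_{j\neq l}|\langle\uu_j,B\uu_l\rangle|^2$, with the maximum over the bulk. The limit in \eqref{eq:dyn} is thus $\Op(\lambda^{1/30})$.
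\end{proof}

\section{Proof of the Window Estimate}

\subsection{Dyson Equation in Configuration Space}

Write $H=D+\lambda V$, where $D:=H_0+\lambda W$ is diagonal. The matrix of variances of $V$ is $S:=\K^k$. For $E\in\R$, let
\[
w_E:=\frac1{|D-E|+\Gamma},\qquad\Omega_E:=\{x\in\cube:|H_0(x)-E|\le1\}.
\]
Each $W(x)$ is a standard Gaussian. Hence, with high probability,
\begin{equation}\label{eq:good}
\norm{W}\le N,\qquad\sum_ih_i\ge(\tfrac32-\tfrac\kappa{10})N.
\end{equation}
The next three lemmas contain everything we use about $D$. They do not involve $V$, and their proofs are given in Section \ref{sec:aux}.

\begin{lemma}[Resonances]\label{lem:res}
With high probability, the following bounds hold for $r\in\{\frac{k-1}2,k\}$, all $E,E'\in\R$ and all $x,x'\in\cube$:
\begin{align}
\K^r[w_E](x)&\preceq1,&&\label{eq:upper}\\
\Av_{\alpha\in[N]^k}w_E(x^\alpha)\,w_{E'}(x'^\alpha)&\preceq\lambda^{-1}&&\text{if }1\le\dist(x,x')\le\sqrt N,\label{eq:two}\\
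\K^r[\one_{|D-E|\le\Gamma}](x)&\succeq\Gamma&&\text{if }E\in\mathcal I_{\kappa/3}\text{ and }|H_0(x)-E|\le20.\label{eq:lower}
\end{align}
\end{lemma}

The estimate \eqref{eq:upper} alone gives $\lambda^{-2}$ in \eqref{eq:two}. The additional factor $\lambda$ expresses the detuning by $W$.

\begin{lemma}[Approximate Solution of the Dyson Equation]\label{lem:dyson}
With high probability, there are functions $\Sigma_E:\cube\to\mathbb C$, $E\in\grid$, with $\gamma_E:=\im\Sigma_E>0$, such that
\begin{equation}\label{eq:Sigma}
\norm{\Sigma_E}\preceq\Gamma,\qquad\gamma_E\succeq\Gamma\ \text{ on }\Omega_E,\qquad\norm{\Sigma_E-\Sigma_{E'}}\preceq\delta^4|E-E'|,
\end{equation}
and such that $m_E:=(D-E-\Sigma_E)^{-1}$ satisfies, for all $Z$-strings $F$,
\begin{equation}\label{eq:dyson}
\Gamma S[m_E]=\Sigma_E+\Op(\delta^2\Gamma),\qquad\Gamma S[Fm_E^2]=\Op(\delta^2).
\end{equation}
Moreover, with $\mu_E:=\one_{\Omega_E}\im m_E$,
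\begin{equation}\label{eq:muav}
\langle F\rangle_{\mu_E}:=\frac{\sum_x\mu_E(x)F(x)}{\sum_x\mu_E(x)}=\mc{F}{E}+\Op(\delta^2).
\end{equation}
\end{lemma}

The average in \eqref{eq:muav} is the counterpart of the thermal value in \cite{ER}. The next lemma plays the role of the stability bound on regular observables there.

\begin{lemma}[Poisson Equation]\label{lem:poisson}
With high probability, for every $E\in\grid$ and every function $f$ with $\langle f\rangle_{\mu_E}=0$, there is a function $v$ supported on $\Omega_E$ such that $\norm{v}\preceq\norm{f}$ and
\begin{equation}\label{eq:poisson}
v\,S[\mu_E]-S[\mu_Ev]=f\quad\text{on }\Omega_E.
\end{equation}
\end{lemma}

Until the end of Section \ref{sec:poly}, we fix $h$ and $W$ for which \eqref{eq:good} and these three lemmas hold. We drop the subscript $E$ when it is clear. Since $\gamma$ may be very small far from the shell, we also use its regularization
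\[
q:=\gamma+\delta|D-E|.
\]
On $\Omega$ we have $\Gamma\preceq\gamma\le|\Sigma|\preceq\Gamma$, and outside $\Omega$ we have $|D-E|\ge\frac12$. It follows that
\begin{equation}\label{eq:basic}
\begin{gathered}
w\preceq|m|\preceq w,\qquad\Gamma+\delta w^{-1}\preceq q\preceq w^{-1},\qquad\bigl||m|^2q-\im m\bigr|\preceq\delta w,\\
q\ge\delta/2\quad\text{and}\quad\im m\preceq\Gamma\quad\text{outside }\Omega .
\end{gathered}
\end{equation}

\subsection{Reduction to Polynomials. Proof of Theorem \ref{th:window}}

Let $\Pol_n$ be the space of vector-valued polynomials of degree at most $n$ in the couplings $g=(g_\alpha)$. We equip it with the norm $\norm{\Psi}^2:=\E_g\sum_x|\Psi(g,x)|^2$. Matrices depending polynomially on $g$ act on polynomials by multiplication. We set
\[
n:=2\lceil\delta^{-4}\rceil,\qquad\norm{\Psi}_{E,\varepsilon}^2:=\norm{w_E^{-1/2}\Psi}^2+\varepsilon^{-2}\norm{q_E^{-1/2}(H-E)\Psi}^2 .
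\]
The first term confines $\Psi$ to the energy shell of $D$, and the second to a spectral window of $H$.

\begin{prop}[Window Estimate for Polynomials]\label{prop:poly}
For all admissible triples, all Pauli strings $B$ and all $\Psi_1,\Psi_2\in\Pol_n$,
\begin{align}
\Gamma\,|\langle\Psi_1,\mathring B\Psi_2\rangle|&\preceq\delta^{1/10}\norm{\Psi_1}_{E_1,\varepsilon}\norm{\Psi_2}_{E_2,\varepsilon},\label{eq:poly}\\
\norm{\Psi_a}_{E_a,\varepsilon}&\preceq\delta^{-3/2}\norm{w_{E_a}^{-1/2}\Psi_a},\qquad a=1,2.\label{eq:polycrude}
\end{align}
\end{prop}

The proof occupies Section \ref{sec:poly}. Eigenvectors are of course not polynomials in $g$. The following form of the moment method closes this gap.

\begin{lemma}[Transfer]\label{lem:transfer}
Let $Q$ be a Hermitian $d\times d$ matrix whose entries are polynomials of degree at most two in $g$, and let $n$ be even. Suppose that $-R\norm{\Phi}^2\le\langle\Phi,Q\Phi\rangle\le0$ for all $\Phi\in\Pol_n$. Then, for any $\rho>0$, the matrix inequality $Q\le\rho$ fails with probability at most $d(1+\rho/R)^{-n}$.
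\end{lemma}

\begin{proof}
The compression $\widehat Q$ of $Q+R$ to $\Pol_n$ has norm at most $R$. For a constant vector $\mathbf v$ and $j\le n/2$, we have $(Q+R)^j\mathbf v\in\Pol_n$, and hence $(Q+R)^{j}\mathbf v=\widehat Q^{j}\mathbf v$. Summing $\norm{(Q+R)^{n/2}\mathbf v}^2$ over an orthonormal basis gives $\E\Tr(Q+R)^n\le dR^n$. The claim follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:window}]
Let $\rho=N^C\delta^{1/10}$ be the constant in \eqref{eq:poly}. Define
\[
Q:=\begin{pmatrix}-\rho(1+J_1^*J_1)&\widetilde B\\ \widetilde B^*&-\rho(1+J_2^*J_2)\end{pmatrix},\qquad
\begin{aligned}
J_a&:=\varepsilon^{-1}q_{E_a}^{-1/2}(H-E_a)w_{E_a}^{1/2},\\ \widetilde B&:=\Gamma w_{E_1}^{1/2}\mathring Bw_{E_2}^{1/2}.
\end{aligned}
\]
By Proposition \ref{prop:poly}, Lemma \ref{lem:transfer} applies with $d=2^{N+1}$ and $1\le R\preceq\delta^{-3}$. Since $n\rho/R\succeq\delta^{-9/10}$, the failure probability is at most $\ee^{-N^2}$. This allows a union bound over the triples and over $B$. On the resulting event, all vectors $\psi_1,\psi_2\in\ell^2(\cube)$ satisfy
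\begin{equation}\label{eq:pointwise}
\Gamma|\langle\psi_1,\mathring B\psi_2\rangle|\le\rho\sum_{a=1,2}\Bigl(\norm{w_{E_a}^{-1/2}\psi_a}^2+\varepsilon^{-2}\norm{q_{E_a}^{-1/2}(H-E_a)\psi_a}^2\Bigr).
\end{equation}
It remains to show that both terms in the bracket are $\Op(\Gamma)$ for a unit vector $\psi$ in the range of $\Pi(E,\varepsilon)$. For the second term, this follows from $q\succeq\Gamma$.

For the first term, let $\widetilde w:=(|D-E|+\widetilde\Gamma)^{-1}$ with $\widetilde\Gamma\ge\Gamma$, and write $\lambda\widetilde w^{1/2}V\widetilde w^{1/2}=\sum_\alpha g_\alpha A_\alpha$. By \eqref{eq:upper}, we have $\sum_\alpha A_\alpha^2=\Gamma\widetilde wS[\widetilde w]\preceq\Gamma/\widetilde\Gamma$. Choose $\widetilde\Gamma\preceq\Gamma$ such that this sum is at most $N^{-3}$. For Hermitian $d\times d$ matrices $A_\alpha$, Theorem 4.1 in \cite{Tropp} states that
\[
\mathbb P\Bigl(\Bigl\lVert\sum g_\alpha A_\alpha\Bigr\rVert\ge t\Bigr)\le2d\exp\Bigl(-\frac{t^2}{2\norm{\sum A_\alpha^2}}\Bigr).
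\]
So with high probability, $\norm{\lambda\widetilde w^{1/2}V\widetilde w^{1/2}}\le\frac12$ for all $E\in\grid$. With $\psi':=\operatorname{sign}(D-E)\psi$, we obtain
\[
\langle\psi,|D-E|\psi\rangle=\langle\psi',(H-E)\psi\rangle-\langle\psi',\lambda V\psi\rangle\le\Gamma+\tfrac12\bigl(\langle\psi,|D-E|\psi\rangle+\widetilde\Gamma\bigr).
\]
Thus $\norm{w^{-1/2}\psi}^2\preceq\Gamma$, and \eqref{eq:pointwise} gives \eqref{eq:window}.
\end{proof}

\section{Factorization of the Hamiltonian. Proof of Proposition \ref{prop:poly}}\label{sec:poly}

\subsection{Approximate Freeness}

Let $\partial_\alpha$ be the derivative with respect to $g_\alpha$. Its adjoint is $\partial_\alpha^*=g_\alpha-\partial_\alpha$. The operator $\sum_\alpha\partial_\alpha^*\partial_\alpha$ multiplies a Hermite polynomial by its degree. Therefore,
\begin{equation}\label{eq:ccr}
\partial_\alpha\partial_{\alpha'}^*=\one_{\alpha=\alpha'}+\partial_{\alpha'}^*\partial_\alpha,\qquad\sum_\alpha\norm{\partial_\alpha\Psi}^2\le j\norm{\Psi}^2\quad\text{for }\Psi\in\Pol_j.
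\end{equation}
We have
\[
H=D+b+b^*,\qquad b:=\lambda N^{-k/2}\sum_\alpha X_\alpha\partial_\alpha .
\]
For free annihilation operators, the term $\partial^*_{\alpha'}\partial_\alpha$ in \eqref{eq:ccr} would be absent, and $bfb^*$ would equal $\Gamma S[f]$. We show that this is nearly true on the energy shell.

\begin{lemma}[Crossing Term]\label{lem:cross}
Let $w:=w_{E_1}+w_{E_2}$, and let $f$ be a function on $\cube$ with $|f|\le w$. Then, as an operator on $\Pol_{n+1}$,
\begin{equation}\label{eq:cross}
w^{1/2}\bigl(bfb^*-\Gamma S[f]\bigr)w^{1/2}=\Op(\delta^2).
\end{equation}
Moreover, for any function $f\ge0$ and any $\Psi\in\Pol_{n+1}$,
\begin{equation}\label{eq:create}
\norm{f^{1/2}b^*\Psi}^2\le(n+2)\,\Gamma\norm{S[f]}\norm{\Psi}^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ccr}, we have $bfb^*-\Gamma S[f]=\Gamma N^{-k}\sum_{\alpha,\alpha'}\partial^*_{\alpha'}X_\alpha fX_{\alpha'}\partial_\alpha$, and this operator preserves $\Pol_{n+1}$. The matrix element of \eqref{eq:cross} between $\Phi,\Psi\in\Pol_{n+1}$ is therefore bounded by
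\[
\Gamma N^{-k}\,\E_g\sum_{y,\alpha,\alpha'}w(y)\Bigl(w(y^{\alpha'})^{1/2}|\partial_{\alpha'}\Phi(y^\alpha)|\Bigr)\Bigl(w(y^{\alpha})^{1/2}|\partial_\alpha\Psi(y^{\alpha'})|\Bigr).
\]
Apply the Cauchy--Schwarz inequality to the two brackets. After the substitution $x=y^\alpha$, the square of the first factor is
\[
\sum_{x,\alpha'}\E_g|\partial_{\alpha'}\Phi(x)|^2\;\Gamma\Av_\alpha w(x^\alpha)\,w\bigl((x^{\alpha'})^\alpha\bigr)\preceq\lambda n\norm{\Phi}^2 .
\]
Here we used \eqref{eq:ccr} and \eqref{eq:two}; note that $1\le\dist(x,x^{\alpha'})\le k$, because $k$ is odd. The second factor is symmetric. Since $\lambda n\lesssim\delta^2$, this proves \eqref{eq:cross}.

By duality, \eqref{eq:ccr} implies $\norm{\sum_\alpha\partial_\alpha^*\Psi_\alpha}^2\le(n+2)\sum_\alpha\norm{\Psi_\alpha}^2$ for $\Psi_\alpha\in\Pol_{n+1}$. Choosing $\Psi_\alpha:=\lambda N^{-k/2}f^{1/2}X_\alpha\Psi$ gives \eqref{eq:create}.
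\end{proof}

Taking $f=w_E$ in \eqref{eq:cross}, and using $\Gamma w_ES[w_E]\preceq1$, we get
\begin{equation}\label{eq:bnorm}
\norm{w_E^{1/2}b^*w_E^{1/2}\Phi}+\norm{w_E^{1/2}b\,w_E^{1/2}\Phi}\preceq\norm{\Phi},\qquad\Phi\in\Pol_n,
\end{equation}
where the second bound is the adjoint of the first. Since $q^{-1}\preceq w/\delta$ and $\varepsilon\ge\delta$, this proves \eqref{eq:polycrude}.

\subsection{Outgoing and Incoming Vectors}

For $E\in\grid$, let $m_+:=m$ and $m_-:=\overline m$, and define
\[
\T_\pm:=q^{-1/2}\,b\,m_\pm\,q^{1/2}.
\]
A \emph{label} is a pair consisting of an energy in $\grid$ and a sign. The subscripts $1$ and $2$ below refer to two labels.

\begin{lemma}[Transfer Operator]\label{lem:P}
For any two labels and any function $f$ with $\norm{f}\le1$, we have on $\Pol_{n+1}$
\begin{equation}\label{eq:P12}
\T_1f\T_2^*=P_{12}[f]+\Op(\delta),\qquad P_{12}[f]:=\frac{\Gamma}{\sqrt{q_1q_2}}\,S\bigl[m_1\overline{m_2}\sqrt{q_1q_2}\,f\bigr].
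\end{equation}
If the labels coincide, then $P:=P_{12}$ does not depend on the sign, and
\begin{equation}\label{eq:P}
P[f]=\frac\Gamma qS[\mu f]+\Op(\delta),\qquad P[1]=\frac\gamma q+\Op(\delta),\qquad\one_{\Omega^c}P[f]=\Op(\delta).
\end{equation}
\end{lemma}

\begin{proof}
With $w=w_{E_1}+w_{E_2}$, the bounds \eqref{eq:basic} give $|m_1m_2|\sqrt{q_1q_2}\preceq w$ and $q_a^{-1}\preceq w/\delta$. So \eqref{eq:P12} follows from \eqref{eq:cross}. The relations \eqref{eq:P} follow from \eqref{eq:basic}, \eqref{eq:upper}, and the imaginary part of the first equation in \eqref{eq:dyson}.
\end{proof}

Since $\gamma\le q$, the operators $\T_\pm^*$ are almost contractions. An eigenvector of a contraction with eigenvalue $-1$ is also an eigenvector of its adjoint. The next lemma rests on a quantitative version of this fact.

\begin{lemma}[Decomposition]\label{lem:phi}
Let $E\in\grid$ and $\delta\le\varepsilon\le\delta^{1/5}$. For $\Psi\in\Pol_n$ with $\norm{\Psi}_{E,\varepsilon}=1$, define
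\[
\varphi_\pm:=q^{-1/2}(m_\pm^{-1}+b^*)\Psi\in\Pol_{n+1}.
\]
Then
\begin{equation}\label{eq:phi}
\norm{\varphi_\pm}\preceq1,\qquad\norm{(1+\T_\pm^*)\varphi_\pm}\preceq\sqrt\varepsilon,\qquad\sqrt\Gamma\,\Psi=\frac1{2\ii}\sqrt{\Gamma/q}\,(\varphi_--\varphi_+)+\Op(\sqrt\delta).
\end{equation}
\end{lemma}

\begin{proof}
We prove the first two bounds for the sign $+$, which we omit; the other sign is identical. We have the exact factorization
\[
(1+bm)(m^{-1}+b^*)=H-E+\bigl(bmb^*-\Gamma S[m]\bigr)+\bigl(\Gamma S[m]-\Sigma\bigr).
\]
Apply it to $\Psi$ and multiply by $q^{-1/2}$. The left-hand side becomes $(1+\T)\varphi$. On the right-hand side, use the definition of $\norm{\Psi}_{E,\varepsilon}$, \eqref{eq:cross} and \eqref{eq:dyson} for the three terms. This gives
\[
\norm{(1+\T)\varphi}\preceq\varepsilon+\delta^{3/2}+\delta^2\preceq\varepsilon.
\]
Lemma \ref{lem:P} gives $\norm{\T^*\varphi}^2\le(1+\Op(\delta))\norm{\varphi}^2$. Hence
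\begin{equation}\label{eq:adjoint}
\norm{(1+\T^*)\varphi}^2=2\re\langle\varphi,(1+\T)\varphi\rangle+\norm{\T^*\varphi}^2-\norm{\varphi}^2\preceq\varepsilon(1+\norm{\varphi})^2 .
\end{equation}
Replacing $\varphi$ by $-\T^*\varphi$ in both arguments and using \eqref{eq:P12}, we obtain
\begin{equation}\label{eq:stat0}
\bigl|\langle\varphi,(f-P[f])\varphi\rangle\bigr|\preceq\sqrt\varepsilon\,(1+\norm{\varphi})^2,\qquad\norm{f}\le1 .
\end{equation}

It remains to bound $\norm{\varphi}$. Let $\chi:=\one_{|D-E|\le\Gamma}$. By \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:basic}, we have $S[|m|^2q\chi]\succeq1\succeq S[|m|^2q]$ on $\Omega$. So there is a number $\vartheta\in(0,1)$ with $\vartheta\succeq1$ such that $P[\chi-\vartheta]\ge0$ on $\Omega$. Outside $\Omega$, this function is $\Op(\delta)$. Thus \eqref{eq:stat0} with $f=\chi-\vartheta$ gives
\[
\vartheta\norm{\varphi}^2\le\norm{\chi\varphi}^2+\Op(\sqrt\varepsilon)(1+\norm{\varphi})^2 .
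\]
Since $\chi/q\preceq w$, the bound \eqref{eq:bnorm} implies $\norm{\chi\varphi}\preceq\norm{w^{-1/2}\Psi}\le1$. Absorbing the last term into the left-hand side yields $\norm{\varphi}\preceq1$. The second bound in \eqref{eq:phi} now follows from \eqref{eq:adjoint}.

Finally, $q^{-1/2}(\varphi_--\varphi_+)=2\ii(\gamma/q)\Psi$. Moreover, $\Gamma(1-\gamma/q)^2\le\Gamma\delta|D-E|/q\preceq\delta w^{-1}$. This gives the last relation in \eqref{eq:phi}.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of \eqref{eq:poly}]
Normalize $\norm{\Psi_a}_{E_a,\varepsilon}=1$, so that $\Gamma\norm{\Psi_a}^2\le1$. Let $\widehat B:=\Gamma q_1^{-1/2}\mathring Bq_2^{-1/2}=\Op(1)$. By the last relation in \eqref{eq:phi}, it suffices to show that
\begin{equation}\label{eq:goal}
|\langle\varphi_1,\widehat B\varphi_2\rangle|\preceq\delta^{1/10},
\end{equation}
where $\varphi_a$ is either of the two vectors associated with $\Psi_a$ and $E_a$. Note that $\sqrt\varepsilon\le\delta^{1/10}$. By \eqref{eq:phi}, for any matrix $A$ that does not depend on $g$,
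\begin{equation}\label{eq:shift}
\langle\varphi_1,A\varphi_2\rangle=\langle\T_1^*\varphi_1,A\T_2^*\varphi_2\rangle+\Op(\sqrt\varepsilon\norm{A}).
\end{equation}
For a function $f$, Lemma \ref{lem:P} turns this into the stationarity relation
\begin{equation}\label{eq:stat}
\langle\varphi_1,f\varphi_2\rangle=\langle\varphi_1,P_{12}[f]\varphi_2\rangle+\Op(\sqrt\varepsilon\norm{f}).
\end{equation}
We distinguish four cases.

\smallskip
\textbf{Case 1.} Suppose that $B$ is not diagonal. Then $\mathring B=B$, and up to phases $B$ flips a set $A$ with $1\le|A|\le\sqrt N$. Let $f_2(y):=|m_1(y^A)m_2(y)|$ and $f_1(y):=f_2(y^A)$. By \eqref{eq:two}, we have $S[f_a]\preceq\lambda^{-1}$. The Cauchy--Schwarz inequality and \eqref{eq:create} give
\[
|\langle\T_1^*\varphi_1,\widehat B\T_2^*\varphi_2\rangle|\le\prod_{a=1,2}\bigl\lVert f_a^{1/2}b^*\sqrt{\Gamma/q_a}\,\varphi_a\bigr\rVert\preceq n\lambda\preceq\delta^2 .
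\]
So \eqref{eq:goal} follows from \eqref{eq:shift}. In the remaining cases, $B=F$ is a $Z$-string.

\smallskip
\textbf{Case 2.} Suppose that $E_1=E_2$. By \eqref{eq:muav}, we may replace $\mathring B$ in \eqref{eq:poly} by $f:=F-\langle F\rangle_\mu$. Then $\widehat B=\Gamma f/q$. If the two signs differ, then $P_{12}[\widehat B]=\Gamma^2q^{-1}S[m_\pm^2f]=\Op(\delta^2)$ by \eqref{eq:dyson}, and \eqref{eq:stat} gives \eqref{eq:goal}.

If the signs agree, let $v$ solve \eqref{eq:poisson}. By \eqref{eq:P},
\[
\widehat B=\bigl(v-P[v]\bigr)-(1-\gamma/q)\,v+\Op(\delta).
\]
This also holds outside $\Omega$, where every term is $\Op(\delta)$. The first bracket contributes $\Op(\sqrt\varepsilon)$ by \eqref{eq:stat}. Next, \eqref{eq:stat0} with the constant function $1$ shows that $\langle\varphi_a,(1-\gamma/q)\varphi_a\rangle\preceq\sqrt\varepsilon$. Since $1-\gamma/q\ge0$, the second term also contributes $\Op(\sqrt\varepsilon)$, by the Cauchy--Schwarz inequality.

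\smallskip
\textbf{Case 3.} Suppose that $\omega:=|E_1-E_2|$ lies in $[\frac14\delta^{1/5}\Gamma,\delta^{-1/2}\Gamma]$, so that $\varepsilon=\delta$. We claim that
\begin{equation}\label{eq:contr}
1-\norm{P_{12}}_{\ell^\infty\to\ell^\infty}\succeq\delta^{2/5}.
\end{equation}
Given this, write $\widehat B=f-P_{12}[f]$ with $\norm{f}\preceq\delta^{-2/5}$. Then \eqref{eq:stat} yields \eqref{eq:goal}, as $\frac12-\frac25=\frac1{10}$.

To prove \eqref{eq:contr}, we may assume $E_2<E_1$. The kernel of $P_{12}$ has modulus $\sqrt{p_1p_2}$, where
\[
p_a(x,y):=\Gamma S_{xy}|m_a(y)|^2\frac{q_a(y)}{q_a(x)},\qquad\sum_yp_a(x,y)=\frac{\gamma_a(x)}{q_a(x)}+\Op(\delta).
\]
If $\gamma_1(x)\le q_1(x)/2$, then $\sum_y\sqrt{p_1p_2}\le\frac34$ by the Cauchy--Schwarz inequality. Otherwise $q_1(x)\preceq\Gamma$, and so $x\in\Omega_{E_1}$. Let $\Gamma_1:=10(\norm{\Sigma_{E_1}}+\Gamma)\preceq\Gamma$, and consider the $y$ with $|D(y)-E_1-\Gamma_1|\le\Gamma$. By \eqref{eq:lower}, their total mass under $p_1(x,\cdot)$ is $\succeq1$. For such $y$, \eqref{eq:Sigma} gives
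\[
|m_{E_1}(y)^{-1}-\Gamma_1|\le\Gamma_1/10,\qquad m_{E_2}(y)^{-1}=m_{E_1}(y)^{-1}+(1+o(1))\omega .
\]
Therefore $|m_1(y)/m_2(y)|\ge1+\omega/(2\Gamma_1)$. On the other hand, $|q_1-q_2|\le2\delta\omega$, so
\[
|q_2/q_1-1|\preceq\delta\omega/\Gamma\le\delta^{1/2}\min\{1,\omega/\Gamma\}
\]
everywhere. Hence $1-\sqrt{p_2/p_1}\succeq\min\{1,\omega/\Gamma\}\succeq\delta^{1/5}$ for these $y$, whenever $S_{xy}>0$. Now \eqref{eq:contr} follows by summing the identity $2\sqrt{p_1p_2}=p_1+p_2-(\sqrt{p_1}-\sqrt{p_2})^2$ over $y$.

\smallskip
\textbf{Case 4.} Suppose that $\omega>\delta^{-1/2}\Gamma$. Then the two shells are separated, and we get \eqref{eq:poly} directly:
\[
\Gamma|\langle\Psi_1,F\Psi_2\rangle|\le\Gamma\norm{w_{E_1}w_{E_2}}^{1/2}\le(2\Gamma/\omega)^{1/2}\le2\delta^{1/4}.\qedhere
\]
\end{proof}

\section{Proof of Auxiliary Results}\label{sec:aux}

Throughout this section, $r\in\{\frac{k-1}2,k\}$. We use two elementary observations. First, fix $A\subset[N]$ with $|A|\le\sqrt N$. For a uniform $\alpha\in[N]^r$, let $T$ be the set of indices outside $A$ that occur an odd number of times in $\alpha$. Each entry of $\alpha$ falls into $A$ with probability at most $N^{-1/2}$, which reduces $|T|$ by one. It repeats an earlier entry with probability $O(N^{-1})$, which reduces $|T|$ by at most two. Therefore,
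\begin{equation}\label{eq:size}
\mathbb P_\alpha(|T|<k/6)\lesssim N^{-k/12}.
\end{equation}
Given $|T|$ and the flips inside $A$, the set $T$ is uniformly distributed.

Second, on the event \eqref{eq:good}, every $x$ with $|H_0(x)-E|\le20$ for some $E\in\mathcal I_{\kappa/3}$ has at least $\kappa N/20$ spins of each sign. We call configurations with the latter property \emph{balanced}.

\subsection{Upper Bounds on Resonances. Proof of \eqref{eq:upper} and \eqref{eq:two}}

The following lemma exploits the randomness of $W$. Its high moment allows union bounds over all configurations.

\begin{lemma}[Oscillatory Sums]\label{lem:osc}
Let $1\le\dist(x,x')\le\sqrt N$, and let $t,t'\in\R$ satisfy $|t|+|t'|\ge N^3$. For any deterministic function $\phi$ with $|\phi|\le1$, the random variable
\[
Y:=\Av_{\alpha\in[N]^r}\phi(\alpha)\exp\bigl(\ii tW(x^\alpha)+\ii t'W(x'^\alpha)\bigr)
\]
satisfies $(\E|Y|^{2N})^{1/(2N)}\le\lambda^{20}$. In particular, this applies with $t'=0$.
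\end{lemma}

\begin{proof}
Let $A$ be the set where $x$ and $x'$ differ. By \eqref{eq:size} and Minkowski's inequality, we may absorb the flips inside $A$ into $x$ and $x'$, and average over the subsets $T\subset A^c$ of a fixed size $r'\in[k/6,k]$. It suffices to obtain the bound $O(N^{-k/60})$, since $N^{-k/60}\le\lambda^{33}$ by \eqref{eq:lambda}.

Let $\Xi(T):=tW(x^T)+t'W(x'^T)$. We have $\E W(y)W(y')=(N^{-1}\sum_iy_iy_i')^k$. Set $a:=|A|/N$ and $\varrho:=1-a-4(r'-|T\cap T'|)/N$. Then
\[
\E\,\Xi(T)\Xi(T')=(t^2+t'^2)(\varrho+a)^k+2tt'(\varrho-a)^k=\sum_{j=0}^k\binom kj\bigl(t+(-1)^jt'\bigr)^2a^j\varrho^{k-j}.
\]
This is a polynomial in $|T\cap T'|$ with non-negative coefficients. The terms $j=0,1$ show that the coefficient of $|T\cap T'|^2$ is $\gtrsim N^{-3}(t^2+t'^2)\gtrsim N^3$. Every power of $|T\cap T'|$ is a positive semidefinite kernel. So for any sets $T_1,\dots,T_{2N}$ and signs $s_p$,
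\[
\operatorname{Var}\Bigl(\sum_ps_p\Xi(T_p)\Bigr)\gtrsim N^3\sum_{i,j}\Bigl(\sum_ps_p\one_{i,j\in T_p}\Bigr)^2 .
\]
The right-hand side is $\gtrsim N^3$ if some pair $\{i,j\}$ lies in exactly one $T_p$. Expanding the power, we conclude that
\[
\E|Y|^{2N}\le\ee^{-cN^3}+\mathbb P(\mathcal A),
\]
where $\mathcal A$ is the event that $2N$ independent uniform $r'$-subsets of $A^c$ cover no pair exactly once.

Call a pair in $T_p$ \emph{old} if it lies in some $T_{p'}$ with $p'<p$. On $\mathcal A$, at least half of all pairs, counted with multiplicity, are old. Order each $T_p$ at random, and match its first element with the second, the third with the fourth, and so on. This selects $M:=2N\lfloor r'/2\rfloor$ pairs. Conditionally on $\mathcal A$, the expected fraction of old pairs among them is at least $\frac12$. Hence this fraction is at least $\frac14$ with probability at least $\frac13$. On the other hand, reveal the ordered sets one matched pair at a time. Only $O(N)$ pairs have been covered at any stage, so each matched pair is old with conditional probability $O(1/N)$. Thus $\mathbb P(\mathcal A)\le3\cdot2^M\,O(1/N)^{M/4}$. The $2N$-th root of this bound is $O(N^{-\lfloor r'/2\rfloor/4})=O(N^{-k/60})$.
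\end{proof}

\begin{proof}[Proof of \eqref{eq:upper} and \eqref{eq:two}]
\textbf{Step 1.} We first work on the coarse scale $\lambda$. Let $\nu$ be the empirical measure of the $2N$ points $\pm2h_i$. By Hoeffding's inequality and a grid argument, with high probability,
\[
|\widehat\nu(t)|\le\min\{1,|t|^{-1}\}+N^{-1/4},\qquad|t|\le1/\lambda .
\]
Let $T$ be a uniform $r'$-subset of $[N]$ with $k/6\le r'\le k$, and let $I$ be an interval of length $\lambda$. For every $x$, the probability that $H_0(x^T)-H_0(x)\in I$ is at most a constant times $\nu^{*r'}(I)$. Esseen's inequality \cite{Petrov} gives
\[
\nu^{*r'}(I)\lesssim\lambda\int_{|t|\le1/\lambda}|\widehat\nu(t)|^{r'}\dd t\lesssim\lambda+N^{-k/24}\lesssim\lambda .
\]
Using \eqref{eq:size} and $\norm{D-H_0}\le\lambda N$, we obtain
\begin{equation}\label{eq:coarse}
\K^r\bigl[(1+|D-E|/\lambda)^{-2}\bigr]\preceq\lambda,\qquad E\in\R.
\end{equation}

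\textbf{Step 2.} We pass to the scale $\Gamma$. We claim that with high probability, for all $E,E'$ and all $x,x'$ as in \eqref{eq:two},
\begin{equation}\label{eq:cells}
\K^r[\one_{|D-E|\le\Gamma}]\preceq\Gamma,\qquad\Av_{\alpha\in[N]^k}\one_{|D(x^\alpha)-E|\le\Gamma}\,\one_{|D(x'^\alpha)-E'|\le\Gamma}\preceq\Gamma^2/\lambda .
\end{equation}
It suffices to consider $E,E'\in\Gamma\mathbb Z\cap[-3N,3N]$. Let $t_0:=N^3/\lambda$, so that $\Gamma t_0\le1$. Let $\chi$ be a smooth cutoff that equals one on $[-1,1]$ and is supported in $[-2,2]$. Majorize each indicator by a Gaussian,
\[
\one_{|u|\le\Gamma}\lesssim\Gamma\int_\R\ee^{-\Gamma^2t^2/2}\ee^{\ii tu}\dd t,
\]
and insert the factor $\chi(t/t_0)$ into each of the integrals. By Lemma \ref{lem:osc}, applied conditionally on $h$, this changes the averages over $\alpha$ by $O(\lambda^{20})$ in $L^{2N}$. So the change is $O(N\lambda^{20})$ outside an event of probability $N^{-2N}$, and we can take a union bound over $x,x',E,E'$. Integrating by parts twice, we see that a truncated integral, including its prefactor $\Gamma$, is $O(\Gamma t_0(1+t_0|u|)^{-2})$. By \eqref{eq:coarse}, the two truncated averages are $\Op(\Gamma t_0\lambda)$ and $\Op(\Gamma^2t_0^2\lambda)$, respectively. This proves \eqref{eq:cells}.

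Finally, cover the range of $D$ by $O(N/\Gamma)$ intervals of length $\Gamma$. Summing \eqref{eq:cells} against the weights costs only logarithmic factors, and gives \eqref{eq:upper} and \eqref{eq:two}.
\end{proof}

\subsection{Lower Bound on Resonances. Proof of \eqref{eq:lower}}

Here we use the randomness of $h$. Fix $W$ with $\norm{\lambda W}\le1$, a balanced $x$, and $\omega\in\Gamma\mathbb Z$ with $|\omega|\le21$. Call an $r$-subset $T\subset[N]$ \emph{resonant} if
\[
\Bigl|-2\sum_{i\in T}h_ix_i+\lambda W(x^T)-\omega\Bigr|\le\Gamma/2 .
\]
Let $\mathcal B$ be the event that fewer than $\Gamma N^{r-1}$ sets are resonant. We show that $\mathbb P(\mathcal B)\le8^{-N}$. Then a union bound over $x$ and $\omega$ proves \eqref{eq:lower}, because we can choose $\omega$ within $\Gamma/2$ of $E-H_0(x)$.

Let $I_\pm:=\{i:x_i=\pm1\}$. By symmetry, assume that $N_+:=|I_+|\ge N/2$. Condition on the fields in $I_-$, and suppose for a contradiction that $\mathcal B$ has conditional probability larger than $8^{-N}$. Then the law $\mathbb Q$ of $(h_i)_{i\in I_+}$ given $\mathcal B$ has relative entropy at most $5N_+$ with respect to the uniform law.

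\smallskip
\textbf{Step 1.} We make $\mathbb Q$ almost a product on small sets, by the pinning argument of \cite{Mont,RT}. Reveal the coordinates in a uniformly random order. Let $d_j$ be the expected relative entropy of the $(j+1)$-th coordinate given the first $j$. By convexity and exchangeability, $d_j$ is non-decreasing. By the chain rule, $\sum_jd_j\le5N_+$. Hence $d_j\le20$ for $j\le3N_+/4$. With $s_0:=\lfloor N^{1/4}\rfloor$, there is therefore a $j\le N_+/2$ such that $d_{j+s_0}-d_j\lesssim s_0/N$. Given the first $j$ coordinates, the expected relative entropy of the next $s_0$ coordinates with respect to the product of their marginals is
\[
\sum_{l=0}^{s_0-1}(d_{j+l}-d_j)\lesssim s_0^2/N .
\]
By the inequalities of Markov and Pinsker, we can fix $j$ coordinates and their values so that the conditional law $\mathbb Q'$ of the remaining coordinates $I'$ has three properties.
\begin{itemize}
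\item[(i)] It is supported on $\mathcal B$.
\item[(ii)] Its marginal densities $\varrho_i$ have average relative entropy at most $60$.
\item[(iii)] For $s\le s_0$ and a uniform $s$-subset $J\subset I'$, the law of $(h_i)_{i\in J}$ has expected total variation distance $O(N^{-1/4})$ from $\bigotimes_{i\in J}\varrho_i$.
\end{itemize}

\textbf{Step 2.} By (ii), at least half of the $i\in I'$ satisfy $\int\varrho_i\log\varrho_i\le120$. For such $i$, truncation gives $\varrho_i\ge\frac12\widetilde\varrho_i$, where $\widetilde\varrho_i$ is a probability density on $[1,2]$ bounded by an absolute constant. By the pigeonhole principle, there is a set $G_+$ of at least $|I'|/(2r)$ such indices for which the means of $\widetilde\varrho_i$ are within $1/r$ of a common value $a_+\in[1,2]$. Likewise, there is $G_-\subset I_-$ with $|G_-|\gtrsim N$ on which $h_i$ is within $1/r$ of some $a_-\in[1,2]$. Let $r_+$ be the integer closest to $ra_-/(a_++a_-)$, and let $r_-:=r-r_+$. Then $r_+\ge k/12$ and $|r_+a_+-r_-a_-|\le2$.

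Let $T_\pm\subset G_\pm$ have sizes $r_\pm$, and draw $h_i$, $i\in T_+$, independently from $\widetilde\varrho_i$. The set $T_+\cup T_-$ is resonant exactly when $\sum_{i\in T_+}h_i$ lies in a certain interval of length $\Gamma/2$, located within distance $15$ of its mean. The characteristic functions of the $\widetilde\varrho_i$ are bounded by $\exp(-c\min\{t^2,1\})$ and have bounded $L^2$ norms, with absolute constants. So the local central limit theorem for densities \cite{Petrov} holds uniformly. Once $r_+$ exceeds an absolute constant, which we ensure by enlarging $C_0$, the probability of resonance is $\sim\Gamma$. For two different sets $T_+$ and $T_+'$, each contains an index missing from the other. Hence both give resonant sets with probability $O(\Gamma^2)$.

\smallskip
\textbf{Step 3.} Let $s:=\lceil\Gamma^{-1/r_+}\rceil$. By \eqref{eq:lambda}, we have $s\to\infty$ and $s\le s_0$, and $s^{r_+}\Gamma\sim1$. Choose a uniform $s$-subset $J\subset I'$ and a uniform $r_-$-subset $T_-\subset G_-$. Let $\mathcal Z$ be the number of $r_+$-subsets $T_+\subset J$ for which $T_+\cup T_-$ is resonant. Under $\mathbb Q'$, property (i) gives
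\[
\E\mathcal Z\lesssim\Gamma N^{r-1}(s/N)^{r_+}N^{-r_-}\lesssim1/N .
\]
Under $\bigotimes_i\varrho_i$, we can generate each $h_i$, $i\in G_+$, by drawing it from $\widetilde\varrho_i$ with probability $\frac12$. With probability at least $1/(8r)$, this happens for at least $s/(8r)$ indices in $J\cap G_+$. Condition on the set of these indices, and count only its subsets $T_+$. By Step 2, this count has mean $\sim1$ and second moment $O(1)$. Hence $\mathcal Z\ge1$ with probability $\gtrsim1$ under the product law. This contradicts (iii), and the proof of Lemma \ref{lem:res} is complete. \qed

\subsection{Dyson Equation. Proof of Lemma \ref{lem:dyson}}

We construct $\Sigma_E$ from all but a small part of the diagonal disorder, and use the remaining part for averaging. Let $\theta:=\lambda^{2/3}$. Write $W=\sqrt{1-\theta^2}\,W_1+\theta W_2$, where $W_1$ and $W_2$ are independent copies of $W$. With high probability, $\norm{W_1},\norm{W_2}\le N$. Define
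\[
D_1:=D-\lambda\theta W_2,\qquad\sigma:=\lambda^{4/3},\qquad\Sigma_E:=\Gamma S\bigl[(D_1-E-\ii\sigma)^{-1}\bigr].
\]
Thus $\Sigma_E$ does not depend on $W_2$. Since $\norm{D-D_1}\le N\lambda^{5/3}\le\sigma/2$, we have $|D_1-E-\ii\sigma|\sim|D-E|+\sigma$. So \eqref{eq:upper} gives $\norm{\Sigma_E}\preceq\Gamma$ and $\norm{\partial_E\Sigma_E}\preceq\Gamma/\sigma=\delta^4$. Summing \eqref{eq:lower} over $\sim\sigma/\Gamma$ disjoint intervals gives $\gamma_E\succeq\Gamma$ on $\Omega_E$. This proves \eqref{eq:Sigma}. We also have the crude bound $\gamma_E\ge\Gamma\sigma/(5N)^2\ge\lambda^4$ everywhere, as soon as $\norm{W_1}\le N$.

Next, we prove an averaging estimate. Let $(W',s)$ be $(W,\lambda)$ or $(W_2,\lambda\theta)$, and condition on $h$ or on $(h,W_1)$, respectively. Then $D-sW'$ is deterministic. Let $f$ and $\zeta$ be deterministic functions on $\cube$ with $\im\zeta\ge\lambda^4$ and $|\zeta-E|\le sN^{-3}$. We claim that on the event \eqref{eq:upper}, apart from a set of probability $2^NN^{-2N}$,
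\begin{equation}\label{eq:star}
\bigl\lVert S\bigl[f(D-\zeta)^{-2}\bigr]\bigr\rVert\preceq\norm{f}/s .
\end{equation}
Indeed, write
\[
(D-\zeta)^{-2}=-\int_0^\infty t\,\ee^{\ii t(\zeta-E)}\ee^{-\ii t(D-E)}\dd t,
\]
and split the integral with the cutoff $\chi(t/t_0)$, where now $t_0:=N^3/s\le1/\Gamma$. After two integrations by parts, the part with $\chi$ is $O(\min\{t_0^2,|D-E|^{-2}\})=O(t_0w_E)$. So it contributes $\Op(t_0\norm{f})$. By Lemma \ref{lem:osc}, the other part contributes at most
\[
\lambda^{20}\norm{f}\int_0^\infty t\,\ee^{-\lambda^4t}\dd t=\lambda^{12}\norm{f}
\]
in $L^{2N}$, at each $x$. Markov's inequality gives \eqref{eq:star}. The same proof works if $(D-\zeta)^{-2}$ is averaged along the segment between two such functions $\zeta$ and $\zeta'$. Hence, with the same probability,
\begin{equation}\label{eq:star2}
\bigl\lVert S\bigl[f(D-\zeta)^{-1}-f(D-\zeta')^{-1}\bigr]\bigr\rVert\preceq\norm{f}\norm{\zeta-\zeta'}/s .
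\end{equation}

These probabilities allow a union bound over $E\in\grid$ and all $Z$-strings $F$. The estimate \eqref{eq:star} with $W'=W_2$, $f=F$ and $\zeta=E+\Sigma_E$ is the second relation in \eqref{eq:dyson}, since $\Gamma/(\lambda\theta)=\delta^2$. Similarly, \eqref{eq:star2} with $W'=W_2$ gives
\begin{equation}\label{eq:mLor}
S\bigl[fm_E-f(D-E-\ii\Gamma)^{-1}\bigr]=\Op(\delta^2),\qquad f\in\{1,\one_{\Omega_E}F\}.
\end{equation}
By \eqref{eq:star2} with $W'=W$, replacing $\Gamma$ by $\sigma$ changes $S[(D-E-\ii\Gamma)^{-1}]$ by $\Op(\sigma/\lambda)=\Op(\delta^2)$. By \eqref{eq:upper}, then replacing $D$ by $D_1$ changes it by $\Op(\lambda\theta/\sigma)=\Op(\delta^2)$. This proves the first relation in \eqref{eq:dyson}. The remaining statement \eqref{eq:muav} is proved in Appendix \ref{app:ens}. \qed

\subsection{Mixing on the Energy Shell. Proof of Lemma \ref{lem:poisson}}

Fix $E\in\grid$, and let $\Theta_R:=\{x:|H_0(x)-E|\le R\}$. We write $y\sim y'$ for neighbors in $\cube$. We first prove a Poincar\'e inequality on a shell of width of order one, and then transfer it to $\mu=\mu_E$.

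\smallskip
\textbf{Step 1.} We claim that for every function $f$ there is a constant $c_f$ such that
\begin{equation}\label{eq:thick}
\sum_{y\in\Theta_4}|f(y)-c_f|^2\preceq\sum_{y\sim y',\ y,y'\in\Theta_{16}}|f(y)-f(y')|^2 .
\end{equation}
Let $\tau_i$ be independent, with $\mathbb P(\tau_i>\beta)=(1+\ee^{2\beta h_i})^{-1}$ for $\beta\in\R$. Set $x_i(\beta):=1$ for $\beta<\tau_i$, and $x_i(\beta):=-1$ otherwise. Then $x(\beta)$ has the Gibbs distribution,
\begin{equation}\label{eq:z}
\mathbb P(x(\beta)=x)=\ee^{-\beta(H_0(x)-E)}\mathfrak z(\beta),\qquad\mathfrak z(\beta):=\ee^{-\beta E}/\Tr\ee^{-\beta H_0}.
\end{equation}
As $\beta$ increases, $x(\beta)$ follows a path on which each step lowers $H_0$ by an amount in $[2,4]$. The probability that this path visits $x\in\Theta_8$ is the integral of \eqref{eq:z} against the rate of leaving $x$, namely
\[
p(x)=\int_\R\ee^{-\beta(H_0(x)-E)}\mathfrak z(\beta)\sum_{i:\,x_i=1}\frac{2h_i}{1+\ee^{-2\beta h_i}}\,\dd\beta .
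\]
The function $\log\mathfrak z$ is concave and has its maximum at $\beta_E=O(1)$. Its second derivative is of order $-N$ for $|\beta-\beta_E|\le1$. Consequently, $\mathfrak z(\beta_E)\preceq p(x)\preceq\mathfrak z(\beta_E)$ on $\Theta_8$.

Let $\xi$ be independent and uniform on $[E-4,E+6]$. Let $x^*\in\Theta_8$ be the first point of the path with $H_0\le\xi$. If the path visits $x\in\Theta_4$ and $\xi\in[H_0(x),H_0(x)+2)$, then $x^*=x$. Thus $\mathbb P(x^*=x)\ge p(x)/5$ on $\Theta_4$, while $\mathbb P(x^*=x)\le p(x)$ on $\Theta_8$.

Resampling $\xi$ moves $x^*$ by at most five steps. Resampling one $\tau_i$ does not change the path of the other spins, and their energy at $x^*$ always lies in $(\xi-6,\xi+2]$. So this moves $x^*$ by distance at most four. The Efron--Stein inequality therefore gives \eqref{eq:thick} with $c_f=\E f(x^*)$, but with the right-hand side summed over the pairs in $\Theta_8$ at distance at most five. Join each such pair by a shortest path. These paths stay in $\Theta_{16}$, and each edge is used $O(N^4)$ times. This proves \eqref{eq:thick}.

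\smallskip
\textbf{Step 2.} Let $r=\frac{k-1}2$, so that $S=\K^r\K\K^r$. Since $\mu\succeq\Gamma^{-1}\one_{|D-E|\le\Gamma}$ and $\mu\preceq w$, Lemma \ref{lem:res} gives $1\preceq\K^r[\mu]\preceq1$ on $\Theta_{16}$. For $y\in\Theta_{16}$, let $\bar f(y)$ and $\mathsf v(y)$ be the mean and the variance of $f$ under the probability measure proportional to $\K^r(y,\cdot)\mu(\cdot)$. Then
\[
\mathcal E(f):=\sum_{x,x'}S_{xx'}\mu(x)\mu(x')|f(x)-f(x')|^2\succeq\sum_{y\sim y',\ y,y'\in\Theta_{16}}\Bigl(|\bar f(y)-\bar f(y')|^2+\mathsf v(y)+\mathsf v(y')\Bigr).
\]
Applying \eqref{eq:thick} to $\bar f$, we find a constant $c$ such that
\[
\mathcal E(f)\succeq\sum_{y\in\Theta_4}\bigl(|\bar f(y)-c|^2+\mathsf v(y)\bigr)\succeq\sum_x\mu(x)|f(x)-c|^2\,\K^r[\one_{\Theta_4}](x).
\]
Configurations in $\Theta_4$ are balanced, and any flip that changes the energy in the direction of $E$ keeps them in $\Theta_4$. So $\K^r[\one_{\Theta_4}]\ge(\kappa/20)^r$ on $\Omega$. Therefore, the Markov generator
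\[
\mathcal Lv:=v\,S[\mu]-S[\mu v],
\]
which is self-adjoint on $\ell^2(\Omega,\mu)$ with quadratic form $\mathcal E/2$, has a spectral gap $\mathfrak g\succeq1$.

Finally, $\Gamma\preceq\mu\preceq\Gamma^{-1}$ on $\Omega$, so $\sum_x\mu(x)\le4^N\min_\Omega\mu$. If $\langle f\rangle_\mu=0$, it follows that
\[
\norm{\ee^{-t\mathcal L}f}\le\min\{1,2^N\ee^{-\mathfrak gt}\}\norm{f}.
\]
Hence $v:=\int_0^\infty\ee^{-t\mathcal L}f\,\dd t$ solves \eqref{eq:poisson}, and $\norm{v}\lesssim N\norm{f}/\mathfrak g\preceq\norm{f}$. \qed

\appendix
\section{Equivalence of Ensembles. Proof of Lemma \ref{lem:ens} and \eqref{eq:muav}}\label{app:ens}

Both ensembles vanish on non-diagonal Pauli strings. So let $F$ be a $Z$-string, and fix $E\in\grid$. Abbreviate $\langle\cdot\rangle:=\can{\cdot}{E}$, and set
\[
p_F:=\frac1{2\pi}\int_{-1}^1\bigl\langle F\ee^{\ii t(H_0-E)}\bigr\rangle\dd t .
\]
In this appendix, $c>0$ may depend on $\kappa$.

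\smallskip
\textbf{Step 1.} We compute $p_F/p_1$. Write $H_0-E=\xi+\xi'$, where $\xi$ and $\xi'$ are the centered energies of the spins inside and outside the support of $F$. They are independent under $\langle\cdot\rangle$. Since $\beta_E=O(1)$, we have, for $|t|\le1$,
\[
|\langle\ee^{\ii t\xi'}\rangle|\le\ee^{-cNt^2},\quad|\im\langle\ee^{\ii t\xi'}\rangle|\lesssim N|t|^3\ee^{-cNt^2},\quad\langle(F-\langle F\rangle)\ee^{\ii t\xi}\rangle=\ii t\langle F\xi\rangle+O(|F|t^2).
\]
The linear term contributes only through the odd function $\im\langle\ee^{\ii t\xi'}\rangle$. Hence $p_F-\langle F\rangle p_1=O(|F|N^{-3/2})$. The usual Gaussian approximation near $t=0$ gives $p_1\sim N^{-1/2}$. Thus
\begin{equation}\label{eq:pF}
p_F/p_1=\langle F\rangle+O(|F|/N).
\end{equation}

\textbf{Step 2.} We show that the frequencies $|t|\ge1$ are negligible. Let $D'\in\{H_0,D\}$. Write $|\langle F\ee^{\ii tD'}\rangle|^2$ as an average over two independent Gibbs samples $x$ and $x'$, and condition on the set $A$ where they differ. Both $F(x)F(x')$ and $\E_W\exp(\ii t\lambda(W(x)-W(x')))$ depend only on $A$, and the $x_i$, $i\in A$, are independent uniform signs. The sites belong to $A$ independently, each with probability at least $c$. Therefore, on the event that the second bound in \eqref{eq:good} holds,
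\[
\E_W|\langle F\ee^{\ii tD'}\rangle|^2\le\E_A\prod_{i\in A}|\cos2th_i|\le\exp\Bigl(-c\sum_i\bigl(1-|\cos2th_i|\bigr)\Bigr).
\]
For $|t|\ge1$, the expectation of the right-hand side over $h$ is exponentially small in $N$, uniformly in $t$. There are only $\ee^{o(N)}$ choices of $F$ and $E$. By Markov's inequality, with high probability,
\[
\int_{|t|\ge1}\ee^{-\Gamma|t|}\,|\langle F\ee^{\ii tD'}\rangle|\,\dd t\le\lambda
\]
for all of them. Let $L(u):=\pi^{-1}\Gamma/(u^2+\Gamma^2)$. By Fourier inversion and $\norm{D'-H_0}\le\lambda N$,
\begin{equation}\label{eq:local}
\langle F\,L(D'-E'')\rangle=p_F+O\bigl(\lambda N+\min\{1,|E''-E|\}\bigr),\qquad E''\in\R .
\end{equation}
In particular, $D'$ lies in any given interval of length $\Gamma$ with Gibbs probability $O(\Gamma)$.

\smallskip
\textbf{Step 3.} Let $|E'-E|\le\Gamma$ and $I:=[E'-\lambda,E'+\lambda]$. Integrate \eqref{eq:local} with $D'=H_0$ over $E''\in I$. Since $|\one_I-\one_I*L|\lesssim\Gamma/(\Gamma+\dist(\cdot,\partial I))$, we obtain
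\[
\langle F\one_I(H_0)\rangle=2\lambda\bigl(p_F+\Op(\lambda)\bigr).
\]
On this window, the Gibbs weight is constant up to a factor $1+O(\lambda)$. Hence the window is non-empty, and
\begin{equation}\label{eq:mcp}
\mc{F}{E'}=p_F/p_1+\Op(\lambda).
\end{equation}
As $|\beta_{E'}-\beta_E|\lesssim\Gamma$, Lemma \ref{lem:ens} follows from \eqref{eq:pF} and \eqref{eq:mcp}.

To prove \eqref{eq:muav}, take $f=\one_{\Omega_E}F$ in \eqref{eq:mLor}, and sum the imaginary part over $\cube$. The matrix $S$ is doubly stochastic. The summand is supported in $\Theta_{4k+1}$, and this set has $O(1/\mathfrak z(\beta_E))$ elements by \eqref{eq:z}. Thus
\[
\mathfrak z(\beta_E)\sum_x\mu_E(x)F(x)=\pi\bigl\langle\one_{\Omega_E}\ee^{\beta_E(H_0-E)}F\,L(D-E)\bigr\rangle+\Op(\delta^2).
\]
We have $|\one_{\Omega_E}\ee^{\beta_E(H_0-E)}-1|\lesssim|D-E|+\lambda N$. By Step 2, the right-hand side is therefore $\pi p_F+\Op(\delta^2)$. Dividing by the same relation for $F=1$ and using \eqref{eq:mcp} gives \eqref{eq:muav}. \qed

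\end{document}
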